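# Conformal spectra and torus partition functions for the principal series of dilute $A_2^{(2)}$ loop models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dilute $A_2^{(2)}$ loop model with crossing parameter $\lambda=\pi/2b$, for every integer $b\ge3$. This series contains the critical Ising loops ($b=3$) and the critical self-avoiding walk ($b=4$). We prove that the whole low-lying spectrum of the periodic transfer matrix converges, with multiplicities, to the spectrum predicted by conformal field theory. The scaled traces converge to sesquilinear forms in Verma characters, and the torus partition function converges to the Coulomb gas formula. In particular, the critical weight of the self-avoiding polygons in a given homology class of a honeycomb torus converges to an explicit quotient of Dedekind eta functions. The proof uses the $T$-system and its closure. It assumes nothing about Bethe roots or about the zeros of the eigenvalues.

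**Keywords:** dilute loop models, self-avoiding polygons, $T$-system, conformal spectrum, modular invariance.

## 1 Introduction

The transfer matrix of a critical lattice model is expected to determine its conformal field theory. On a row of $N$ sites, the logarithms of its leading eigenvalues should be spaced at order $1/N$ according to the conformal weights, and its traces should tend to combinations of Virasoro characters [7]. For loop models these traces count curves, so the prediction is also a statement about random geometry.

The dilute $A_2^{(2)}$ model of Izergin, Korepin and Nienhuis [8] includes the critical honeycomb $O(n)$ model. Di Francesco, Saleur and Zuber [6] predicted its torus partition function by a Coulomb gas argument, and its Bethe ansatz was studied in [9]. Morin-Duchesne and Pearce [2] built its fusion hierarchy on the cylinder, and Boileau, Morin-Duchesne and Saint-Aubin [1] did so on the strip. The conclusion of [1] names the long-term aim, which is to control all the excited states and to identify the scaled traces. Functional relations have been used to compute groundstates [3] and to treat site percolation [4]. A general formula for the periodic traces is conjectured in [5] on the dense branch. These computations assume the location of the zeros of the eigenvalues, and they assume that no other eigenvalue approaches the top of the spectrum.

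Rigorous results are more limited. The Ising partition function on the torus is classical [15]. For the six-vertex model, the energies of large families of Bethe states are known [14], and the height function converges to the Gaussian free field in a range of parameters [13]. For the honeycomb self-avoiding walk, the connective constant is known [11], and recent preprints determine several critical exponents [12]. To our knowledge, neither the full conformal spectrum nor the limit of a torus partition function was known for this walk.

We prove both for all $\lambda=\pi/2b$ with $b\ge3$. The main difficulty is that the transfer matrix is not self-adjoint, so nothing confines its eigenvalues or bounds their number. We replace self-adjointness by a maximum principle for the closed $T$-system, which bounds every eigenvalue, and by a subharmonicity argument, which counts the large ones. A sum rule then quantises the large eigenvalues, and modular invariance fixes their multiplicities. The sum rule is a rigorous form of the dilogarithm method of Klümper and Pearce [10]. Its formulation with symbols follows the viewpoint of [16, 17], and the use of modular invariance goes back to Cardy [7]. Our geometry is the torus; the strip of [1] is not treated.

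Section 2 defines the model and states the results. Section 3 sets up the functional relations, and Section 4 derives the bounds that hold for all eigenvalues. Section 5 quantises the low-lying spectrum, and Section 6 takes the scaling limit. Section 7 lists what remains open. Three technical proofs are in Appendix A.

## 2 The model on the torus

### 2.1 Face operator and transfer matrix

Throughout, $b\ge3$ is an integer and
$$\lambda=\frac{\pi}{2b},\qquad \beta=-2\cos4\lambda,\qquad g=2-\frac2b .$$
Each face of an $M\times N$ square lattice on the torus carries one of nine tiles, with the weights of [1].

| Tile | Weight |
|---|---|
| empty | $\rho_1=\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u)$ |
| one arc, at the upper left or lower right corner | $\sin2\lambda\sin(3\lambda-u)$ |
| one arc, at one of the other two corners | $\sin2\lambda\sin u$ |
| one straight segment | $\sin u\sin(3\lambda-u)$ |
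| two arcs of the first kind | $\sin(2\lambda-u)\sin(3\lambda-u)$ |
| two arcs of the second kind | $-\sin u\sin(\lambda-u)$ |

The segments must close into loops, and each contractible loop has weight $\beta$. The tile weights are non-negative for $\lambda\le u\le2\lambda$. A rotation by $90^\circ$ changes $u$ into $3\lambda-u$.

Orient the non-contractible loops arbitrarily. Let $d'$ be their net rightward flux through a vertical cycle and $d$ their net upward flux through a horizontal cycle. We write $Z_{M,N}(d',d)$ for the total weight of the oriented configurations with these fluxes. Reversing all orientations shows that $Z_{M,N}(d',d)=Z_{M,N}(-d',-d)$.

Now orient all the loops, and give each left or right quarter turn the phase $e^{\pm i(\pi-4\lambda)/4}$. A contractible loop then collects the factor $\beta$, and a non-contractible one collects no phase. This is the nineteen-vertex form of the model. Let $\mathbf T(u)$ be its row transfer matrix on $(\mathbb C^3)^{\otimes N}$, with a factor $\omega^{\pm1}$ for an arrow that crosses a fixed seam rightwards or leftwards. We write $\omega=e^{i\pi\varepsilon}$. The matrices $\mathbf T(u)$ commute and preserve the sector $\mathsf V_{N,d}$ of flux $d$, and
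$$\operatorname{tr}_{\mathsf V_{N,d}}\mathbf T(u)^M=\sum_{d'}\omega^{d'}Z_{M,N}(d',d).\tag{2.1}$$

### 2.2 Results and skeleton of the proof

Let $\kappa=\kappa(u)$ be the partition function per face, defined in (3.1) below. For $\tau=\tau_1+i\tau_2$ with $\tau_2>0$, we write $q^a=e^{2\pi i\tau a}$ and $\bar q^{\,a}=e^{-2\pi i\bar\tau a}$. We denote by $\eta$ the Dedekind function and by $p(k)$ the number of partitions of $k$, and we put
$$h(\varepsilon)=\frac{\varepsilon^2}{4g}-\frac1{24}.$$

**Theorem 2.1.** *Let $\lambda\le u\le2\lambda$ and $\arg\tau=\pi(1-u/3\lambda)$. Let $M,N\to\infty$ with $M/N\to|\tau|$.*

*(i) For each $d$, locally uniformly in $(\zeta,\varepsilon)\in\mathbb C^2$,*
$$\det{}_{\mathsf V_{N,d}}\big(1-\zeta\kappa^{-MN}\mathbf T(u)^M\big)\to\prod_{j\in\mathbb Z}\prod_{k,\bar k\ge0}\Big(1-\zeta\,q^{h(\varepsilon+2j-gd/2)+k}\,\bar q^{\,h(\varepsilon+2j+gd/2)+\bar k}\Big)^{p(k)p(\bar k)} .$$

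*(ii) For each $d$, locally uniformly in $\varepsilon$,*
$$\kappa^{-MN}\operatorname{tr}_{\mathsf V_{N,d}}\mathbf T(u)^M\to\frac1{\prod_{n\ge1}|1-q^n|^2}\sum_{j\in\mathbb Z}q^{h(\varepsilon+2j-gd/2)}\,\bar q^{\,h(\varepsilon+2j+gd/2)} .$$

*(iii) For all $d',d$,*
$$\kappa^{-MN}Z_{M,N}(d',d)\to\sqrt{\frac g{4\tau_2}}\;\frac1{|\eta(\tau)|^2}\exp\Big(-\frac{\pi g}{4\tau_2}|d'+d\tau|^2\Big).$$
*For every $A>0$, the left side is $O(e^{-A(|d|+|d'|)})$, uniformly along the sequence.*

By Hurwitz's theorem, (i) says that the eigenvalues of $\kappa^{-MN}\mathbf T^M$ that stay away from zero converge, with their algebraic multiplicities, to the conformal ones. None is missing and there is no other. Part (ii) is the formula of Conjecture 1 of [5], here on the dilute branch and in the vertex representation.

If each non-contractible loop has weight $2\cos\chi$, the partition function is $\sum_{d',d}\cos(\chi\gcd(d',d))\,Z_{M,N}(d',d)$. So (iii) proves the formula of [6] for all $\chi\in\mathbb C$.

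**Corollary 2.2.** *Consider the honeycomb lattice on a torus of $M\times N$ rhombic cells, with $M/N\to|\tau|$ and $\arg\tau=2\pi/3$. Let $w=d'+d\tau$ with $\gcd(d',d)=1$. Summing over the self-avoiding polygons $\gamma$ of homology class $\pm w$, we have*
$$\sum_\gamma\Big(\sqrt{2+\sqrt2}\Big)^{-|\gamma|}\;\longrightarrow\;\sqrt{\frac3{8\tau_2}}\;\frac{\eta\big(3i|w|^2/2\tau_2\big)^3}{|\eta(\tau)|^2}.$$

The proof is carried out at a non-real twist, where no degeneracy occurs, and is then continued analytically. It has four steps.

1. We bound all the eigenvalues and count the large ones.
2. We show that each large eigenvalue has conformal weights in an explicit discrete set.
3. Discreteness makes the multiplicities invariant under deformations of the twist and of the length $N$. This gives limits for the traces, with unknown coefficients.
4. The rotation of the lattice by $90^\circ$ determines these coefficients.

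From now on $Y=\operatorname{Im}\varepsilon>0$ is fixed. Constants $c,C>0$ and error terms are uniform in $N$, $d$, $\operatorname{Re}\varepsilon$ and the eigenvalue.

## 3 Functional relations

### 3.1 Normalisation

We write $u=\lambda(\frac32+ix)$, $y=\operatorname{Im}x$ and $\theta=\pi x/3$. The interval $\lambda\le u\le2\lambda$ becomes $x\in i[-\frac12,\frac12]$, and $\tau=i|\tau|e^\theta$. For a function $A$ we put
$$A^{[c]}(x)=A(x+ic),\qquad A^\pm=A^{[\pm1]},\qquad \mathcal DA=A^+A^-/A .$$

The positive kernel $K(x)=\sinh2\theta/(\sqrt3\sinh3\theta)$ has Fourier transform $1/(2\cosh k-1)$. Define $\psi$ by $\log\psi^{[b]}=K*\log\cosh(\lambda\,\cdot)$. Then $\psi$ is holomorphic and zero-free for $-1<y<2b+1$, and $\mathcal D\psi=-i\sinh\lambda x$. It continues meromorphically, with all its zeros and poles on the imaginary axis. We set
$$\kappa_a=\psi^{[a]}\psi^{[2b-a]},\qquad \kappa=\kappa_{5/2},\qquad B=\frac{2\cosh\theta-\sqrt3}{2\cosh\theta+\sqrt3}.\tag{3.1}$$
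Each $\kappa_a$ is even and satisfies $\mathcal D\kappa_a=\sinh\lambda(x+ia)\sinh\lambda(x-ia)$. For $\frac52\le a\le b+\frac12$ it is holomorphic and zero-free in $|y|<\frac72$. Also $\kappa(\pm3i/2)=\sin2\lambda\sin3\lambda$.

We have $\mathcal DB=1$ and $B^{[3]}=1/B$. The function $-\psi^{[-3/2]}/\psi^{[2b-3/2]}$ also solves $\mathcal DA=1$, has the same zeros in $|y|\le1$ and tends to $1$ at infinity. It equals $B$, because the equation $\ell^++\ell^-=\ell$ has no non-zero bounded solution. Consequently
$$\hat\kappa:=\kappa B^-=-\psi^{[5/2]}\psi^{[-5/2]},\qquad \hat\kappa^{[2b]}=\kappa B^+ ,\tag{3.2}$$
and $\hat\kappa$ is holomorphic and zero-free for $\frac32<y<2b-\frac32$.

We allow inhomogeneities, so that the face in column $j$ has parameter $x-\xi_j$. An *eigenvalue* means a joint eigenvalue $T(x)$ of the commuting family, counted with algebraic multiplicity. It is a Laurent polynomial in $e^{2\lambda x}$, of period $2bi$. We put
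$$t_0=\prod_jB(x-\xi_j),\qquad t_1=\frac{T}{\prod_j\kappa(x-\xi_j)},\qquad \hat t=\frac{t_1}{t_0^-}.$$
By (3.2) and the periodicity of $T$, we have $\hat t^{[2b]}=t_1/t_0^+$.

### 3.2 The $T$-system and its closure

We present the hierarchy of [1, 2] through vectors. The algebra below uses only the periodicity of $T$, a point that matters in Appendix A.2.

For $p\in\frac12+2\mathbb Z$, choose three-component vectors $v_p$ with $\det(v_{p-2},v_p,v_{p+2})=1$ and
$$v_{p+3}-\hat t^{[p+1/2]}v_{p+1}+\hat t^{[p-1/2]}v_{p-1}-v_{p-3}=0 \tag{3.3}$$
whenever the indices lie in this class. For the other half-integers $p$, put $v_p=v_{p-1}\times v_{p+1}$. This last formula and (3.3) then hold for all half-integers. For the bilinear scalar product,
$$\langle v_p,v_{p+1}\rangle=0,\qquad\langle v_p,v_{p+3}\rangle=1,\qquad\langle v_p,v_{p+5}\rangle=\hat t^{[p+5/2]} .$$

The vectors $\tilde v_p=t_0^{[p+3/2]}v_p$ satisfy the same relations with $\hat t^{[2b]}$ in place of $\hat t$. Hence $v_{p+2b}=\mathcal M\tilde v_p$ in the first class and $v_{p+2b}=(\mathcal M^{\mathsf T})^{-1}\tilde v_p$ in the second, with $\det\mathcal M=1$. For $m\ge-1$ define
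$$t_m^{[(p+r)/2]}=\langle v_p,\tilde v_r\rangle\quad\text{for }p-r=2m+3,\qquad z=t_{b-1}^{[1/2]}t_{b-1}^{[-1/2]}-t_{b-2}^{[1/2]}t_{b-2}^{[-1/2]} .\tag{3.4}$$
This gives $t_{-1}=0$ and the previous $t_0$ and $t_1$. By (3.3), $t_m/t_0^{[-m]}$ is a polynomial in $\hat t^{[-m+1]},\dots,\hat t^{[m-1]}$.

**Lemma 3.1.** *Let $\mu_1,\mu_2,\mu_3$ be the eigenvalues of $\mathcal M$ or of $\mathcal M^{-1}$, according to the parity of the shift at which the identities are read. Then*
$$t_m^+t_m^-=t_m+t_{m-1}t_{m+1},\tag{3.5}$$
$$z^{[1/2]}z^{[-1/2]}=\prod_{i=1}^3(t_{b-1}+\mu_it_{b-2}),\tag{3.6}$$
$$\mu_1+\mu_2+\mu_3=J:=t_b-\hat t^{[b]}t_{b-2}+t_{b-3}^++t_{b-3}^- .\tag{3.7}$$

*Proof.* Equation (3.5) is Lagrange's identity for $\langle v_{p-1}\times v_{p+1},\tilde v_{r-1}\times\tilde v_{r+1}\rangle$. Equation (3.7) is the trace of $\mathcal M$ in the basis $\tilde v_{p-2},\tilde v_p,\tilde v_{p+2}$, whose dual basis is $\tilde v_{p+1},\ \tilde v_{p+3}-\hat t^{[2b+p+1/2]}\tilde v_{p+1},\ \tilde v_{p-1}$.

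For (3.6), continuity lets us take $\mathcal M$ diagonal. Put $v=\tilde v_p$ and $v'=\tilde v_{p+1}$, and read all functions at the shift $p+b+\frac12$. Then $t_{b-2}=\langle v',\mathcal Mv\rangle$ and $t_{b-1}=\langle v',\mathcal M^{-1}v\rangle$. Since $\langle v,v'\rangle=0$, we have in components
$$t_{b-1}+\mu_1t_{b-2}=(\mu_1-\mu_2)(\mu_1-\mu_3)\,v^{(1)}v'^{(1)},$$
and cyclically. Lagrange's identity gives $z^{[-1/2]}=\det(v,\mathcal Mv,\mathcal M^2v)$ and $z^{[1/2]}=\det(v',\mathcal M^{-1}v',\mathcal M^{-2}v')$. Evaluating the two Vandermonde determinants gives (3.6). ∎

The integrable input is the following result. It is proved in [2] in the periodic dilute Temperley–Lieb algebra, which acts on $\mathsf V_{N,d}$ through oriented diagrams.

**Theorem 3.2** ([2, Sections 5 and 6]). *If $T$ is an eigenvalue, then $t_m\prod_j\kappa_{m+3/2}(x-\xi_j)$ is a Laurent polynomial in $e^{2\lambda x}$ for each $m\ge0$, and $J$ does not depend on $x$.*

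Up to a constant and a shift, these polynomials are the eigenvalues of the fused matrices $\mathbf T^{m,0}$ of [2]. The constancy of $J$ is the closure relation.

As $\operatorname{Re}x\to\pm\infty$, the face operator becomes triangular in the horizontal arrow. Reading off its diagonal gives $t_1\to1+2\cos\varphi_\pm$, with $\varphi_\pm=\pi(\varepsilon\mp gd/2)$. By (3.3),
$$t_m\to\chi_m(\varphi_\pm),\qquad \chi_m(\varphi)=\frac{\sin\frac{(m+1)\varphi}2\sin\frac{(m+2)\varphi}2}{\sin\frac\varphi2\,\sin\varphi}.$$
These limits are non-zero because $Y>0$. They also show that $\{\mu_i\}=\{1,\mu,\mu^{-1}\}$, with $\mu=e^{ib\varphi_+}=e^{ib\varphi_-}$.

We also use the constant solutions of (3.5) and (3.6),
$$t_m=\frac{\sin((m+s)\alpha)\sin((m+s+1)\alpha)}{\sin\alpha\sin2\alpha},\qquad\alpha=\frac{\pi\nu}{b-1+s},\qquad\mu=e^{2\pi i\nu},\qquad 0\le s\le1 .\tag{3.8}$$
They go from $t_m=\chi_{m-1}(2\alpha)$ at $s=0$ to $t_m=\chi_m(2\alpha)$ at $s=1$. If $\nu\notin\mathbb R$, then $t_1,\dots,t_{b-1}$ and $z$ never vanish. For $\nu=ibY/2$ they are positive, and we write $\chi_m^*=\chi_m(i\pi Y)$.

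### 3.3 Fusing two columns

**Lemma 3.3.** *Give two adjacent columns, away from the seam, the inhomogeneities $\pm i\sigma$, in the appropriate order.*

*(i) If $\sigma=1$, the list of the functions $t_1$ consists of the list for the row in which these columns are replaced by one column with $\xi=0$, together with functions that vanish at $i/2$ or $-i/2$.*

*(ii) If $\sigma=\frac32$, it consists of the list for the row in which these columns are removed, together with functions that vanish at $0$.*

*Proof.* We use the local relations of [1, Section 3.2], rotated by $90^\circ$. For $\sigma=1$, the black triangle is an injection $\mathbb C^3\to\mathbb C^3\otimes\mathbb C^3$ that preserves the flux. It pushes through the two faces and leaves one face, with the factor $\mathcal D\kappa$. Its image therefore defines an invariant subspace, on which the normalised matrix is that of the shorter row.

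At one of the points $x=\pm i/2$, the two faces have $u=0$ and $u=2\lambda$, and together they factor through the triangle. The matrix induced on the quotient vanishes there.

For $\sigma=\frac32$, the dashed arc pushes through with the factor $\kappa^{[3/2]}\kappa^{[-3/2]}$. At $x=0$ the two faces have $u=0$ and $u=3\lambda$, and they factor through this arc. ∎

## 4 Bounds on the whole spectrum

### 4.1 A maximum principle

Let $P_c(x)=1/(4c\cosh(\pi x/2c))$, a kernel of mass $\frac12$. If $A$ is bounded and holomorphic in $|y|\le c$, the Poisson–Jensen formula gives on the real line
$$\log|A|\le P_c*\log|A^{[c]}A^{[-c]}| .\tag{4.1}$$
For $c=1$ it also gives $\log|A^{[1/2]}A^{[-1/2]}|\le P'*\log|A^+A^-|$, where $P'$ is a positive kernel of mass $1$. If $A$ has a bounded logarithm in the strip, both hold as equalities of complex logarithms.

For positive functions $A=(A_1,\dots,A_{b-1},A_z)$, put $A_0=|t_0|$ and define an increasing map $\Phi$ by
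$$\begin{aligned}\log\Phi(A)_m&=P_1*\log(A_m+A_{m-1}A_{m+1}),\qquad 1\le m\le b-2,\\ \log\Phi(A)_{b-1}&=P_{1/2}*\log\Big(A_z+\exp\big[P'*\log(A_{b-2}+A_{b-3}A_{b-1})\big]\Big),\\ \log\Phi(A)_z&=P_{1/2}*\sum_i\log\big(A_{b-1}+|\mu_i|A_{b-2}\big).\end{aligned}$$

**Proposition 4.1.** *Consider a horizontal line on which $|t_0|\le1$, at distance less than $\frac52$ from every $\xi_j$. On this line, every eigenvalue satisfies*
$$|t_m|\le\chi_m^*\quad(1\le m\le b-1),\qquad\log|t_1|\le\chi_2^*\,K*|t_0| .\tag{4.2}$$

*Proof.* By Theorem 3.2, the functions $t_1,\dots,t_{b-1}$ are holomorphic and bounded within distance $1$ of the line. By (3.4)–(3.6) and (4.1), the vector $A=(|t_1|,\dots,|t_{b-1}|,|z|)$ satisfies $A\le\Phi(A)$.

The constant solution $A^*$ with $s=1$ and $\nu=ibY/2$ satisfies $\Phi(A^*)\le A^*$. Let $\mathbf v=(1,\dots,1,\frac74)$, and take the least $r\ge0$ such that $A\le e^{r\mathbf v}A^*$. If $r>0$, comparing degrees of homogeneity gives $\Phi(e^{r\mathbf v}A^*)\le e^{r'\mathbf v}A^*$ for some $r'<r$. This contradicts the minimality of $r$, so $A\le A^*$.

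The first component of $A\le\Phi(A)$ now gives $\log^+|t_1|\le P_1*(\log^+|t_1|+\chi_2^*|t_0|)$. We iterate this and use $\sum_{n\ge1}P_1^{*n}=K$. ∎

To apply (4.2), we note that
$$|B(x)|\le\exp\big(-c\,\delta\,e^{-\pi|\operatorname{Re}x|/3}\big)\qquad\text{for }|y|\le\tfrac32-\delta.\tag{4.3}$$

### 4.2 Counting the large eigenvalues

Fix $x_0\in i[-\frac12,\frac12]$. Let $\mathcal N_N(E)$ be the number of eigenvalues of the homogeneous row, in all sectors together, with $|t_1(x_0)|\ge e^{-E/N}$.

**Proposition 4.2.** *For every $\delta>0$ and $E\ge1$, we have $\mathcal N_N(E)\le\exp(C_\delta N^\delta\sqrt E)$.*

*Proof.* Let $x_\pm(\zeta)$ be conformal maps from the unit disc onto $|y|<\frac32$, with $x_\pm(0)=x_0$ and $x_\pm(1)=\pm3i/2$. Give the faces the parameters $x_+(\zeta)$ and $x_-(\zeta)$ alternately, and call the normalised transfer matrix $\mathbf t(\zeta)$.

Let $\Omega$ be a subdomain of the disc that contains $0$ and whose closure meets the circle only at $1$. Near $1$, we take it to be a sector of opening $\pi/(1+\delta)$, symmetric about the radius. By (4.2) and (4.3), the logarithm of the spectral radius of $\mathbf t(\zeta)$ is at most $C/(N|1-\zeta|)$ on $\Omega$.

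Let $r=\mathcal N_N(E)$, and let $\Pi(\zeta)$ be the product of the $r$ largest moduli of eigenvalues of $\mathbf t(\zeta)$. This is the spectral radius of an exterior power, so $\log\Pi$ is subharmonic [18]. Therefore
$$U(\zeta)=\frac CN\operatorname{Re}\frac1{1-\zeta}-\frac1r\log\Pi(\zeta)$$
is non-negative and superharmonic on $\Omega$, and $U(0)\le CE/N$.

Next let $|1-\zeta|\le2\varrho$ with $\varrho$ small. Each normalised face is, up to $O(\varrho)$, a pair of dashed arcs, and the two kinds of pairs alternate. Expand the $O(\varrho)$ terms, and the whole face at the seam, into tensors that fix the arrows on the four edges of a face. In each resulting term, a vertical edge is either fixed or joined to a neighbour on the same side of the row. Hence
$$\mathbf t(\zeta)=\sum_\alpha c_\alpha|a_\alpha\rangle\langle a'_\alpha|,\qquad\sum_\alpha|c_\alpha|\le C(1+C\varrho)^N .$$

An overlap $\langle a'_\alpha|a_{\alpha'}\rangle$ is a product over open paths with fixed ends, so its modulus is at most $1$. The non-zero eigenvalues of $\mathbf t(\zeta)$ are those of the matrix $\sqrt{c_\alpha}\langle a'_\alpha|a_{\alpha'}\rangle\sqrt{c_{\alpha'}}$. By Schur's inequality, the sum of their squared moduli is at most $Ce^{C\varrho N}$.

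It follows that $U\ge\frac12\log r-C\varrho N-C$ on the disc of centre $1-\varrho$ and radius $\varrho/2$. Seen from $0$ in $\Omega$, this disc has harmonic measure at least $c\varrho^{1+\delta}$. Thus
$$\log r\le C+C\varrho N+CE/(N\varrho^{1+\delta}).$$
We take $\varrho=\sqrt E/N$. If this number is not small, the bound $r\le3^N$ suffices. ∎

## 5 Quantisation of the low-lying spectrum

In this section, two columns have inhomogeneities $\pm i\sigma$ with $0\le\sigma\le1$, and the others have $\xi_j=0$. The two special columns contribute to $t_0$ a product of two factors of the form $(\cosh\theta-a)/(\cosh\theta+a)$ with $a\ge0$. So $|t_0|\le|B|^{N-2}$ on $|y|<\frac32$, and Proposition 4.1 applies in this whole strip. We put
$$L=\frac3\pi\log N,\qquad N_\sigma=N-2+2\cos\frac{\pi\sigma}3,\qquad\mathcal S(\varepsilon)=\big\{h(\varepsilon+2j)+k:\ j\in\mathbb Z,\ k\in\tfrac12\mathbb Z\big\}.$$
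Since $Y>0$, the imaginary part of a point of $\mathcal S(\varepsilon)$ determines $j$, and this set is uniformly discrete.

Let $\gamma>0$ be a sufficiently small constant. We call an eigenvalue *low* if $|t_1(x_0)|\ge\exp(-N^{\gamma-1})$.

**Proposition 5.1.** *For large $N$, every low eigenvalue has weights $\Delta\in\mathcal S(\varepsilon-gd/2)$ and $\bar\Delta\in\mathcal S(\varepsilon+gd/2)$ such that*
$$\log t_1(x)=-\frac{2\pi}{N_\sigma}\big(\Delta e^\theta+\bar\Delta e^{-\theta}\big)+o(1/N)\tag{5.1}$$
*uniformly on bounded subsets of $|y|\le\frac32$. Moreover $|\Delta|+|\bar\Delta|\le C+CN\log^-|t_1(x_0)|$.*

The bar in $\bar\Delta$ does not denote complex conjugation. The proof occupies the rest of the section.

### 5.1 Behaviour in the physical strip

By (4.2) and (4.3), the function $U=\frac CN\operatorname{Re}\cosh\theta-\log|t_1|$ is non-negative and superharmonic in $|y|<\frac32-\gamma$. For a low eigenvalue, $U(x_0)\le CN^{\gamma-1}$.

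We apply the Riesz representation in this strip. Near $\operatorname{Re}x=X$ and away from the edges, the number of zeros of $t_1$ and the means of $U$ on horizontal unit segments are at most $CN^{\gamma-1}e^{\pi|X|/(3-2\gamma)}$. In particular,
$$H(X):=\max_{|y|\le1/2}\int_X^{X+1}\log^-|t_1(x'+iy)|\,dx'\le CN^{2\gamma}\qquad\text{for }|X|\le L+O(1).\tag{5.2}$$

It also follows that $t_1$ has no zeros for $|\operatorname{Re}x|\le0.6L$ and $|y|\le\frac43$. By Harnack's inequality, a branch of $\log t_1$ has real part and derivative $O(N^{-1/3})$ slightly inside this region. Since $\mathcal Dt_1=1+t_0t_2/t_1$ and $t_0$ is tiny there, we obtain $t_1=1+O(N^{-1/3})$ for $|\operatorname{Re}x|\le L/2$ and $|y|\le\frac54$.

**Lemma 5.2.** *Let $R\le L$, and suppose that $|t_1-1|\le\frac12$ for $|\operatorname{Re}x|\le R$ and $|y|\le\frac54$. There are constants $a,\bar a$ such that, for $|\operatorname{Re}x|\le R-1$ and $|y|\le1$,*
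$$\log t_1=-ae^\theta-\bar ae^{-\theta}+O\big(e^{-5\pi(R-|\operatorname{Re}x|)/3}\big).$$

*Proof.* The function $r=\log\mathcal Dt_1$ is holomorphic near the real axis, where it is $O(|t_0|)$. The difference $\log t_1-K*(r\mathbf 1_{[-R,R]})$ is a bounded solution of $\ell^++\ell^-=\ell$ on $|\operatorname{Re}x|\le R-\frac12$. It therefore continues to a $6i$-periodic function, with modes $e^{n\theta}$ for $n\equiv\pm1\bmod6$ only. Cauchy's estimates give the claim for this difference.

The convolution has the same form, by (4.3) and because $K(x)=3^{-1/2}e^{-\pi|x|/3}+O(e^{-5\pi|x|/3})$. ∎

We use the lemma with $R=L/2$. Evaluating $U\ge0$ at $L/4\pm i$ gives $\operatorname{Re}(ae^{\pm i\pi/3})\ge-C/N-|\bar a|N^{-1/2}$. The same holds with $a$ and $\bar a$ exchanged. Combining these inequalities with the value at $x_0$, we get
$$|a|+|\bar a|\le C/N+C\log^-|t_1(x_0)| .$$
The expansion extends to $|y|\le\frac32$ through $\mathcal Dt_1=1+O(t_0)$.

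It remains to prove that $N_\sigma a/2\pi$ is within $o(1)$ of $\mathcal S(\varepsilon-gd/2)$. The statement for $\bar a$ follows by the reflection $x\mapsto-x$, which preserves the functional relations.

### 5.2 The plateau

On the cylinder $\mathbb C/2bi\mathbb Z$, let $\mathsf w=\log|\kappa|$ for $|y|\le\frac52$ and $\mathsf w=\log|\hat\kappa|$ for $\frac52\le y\le2b-\frac52$. This function is continuous, by (3.2). We put $\Lambda=\log|T|-N\mathsf w$. The following bound is proved in Appendix A.1.

**Lemma 5.3.** *There is a constant $R_0$ with the following property. Let $H_*=1+\sup_{|X|\le L+R_0}H(X)$. Then $\Lambda\le CH_*$ for $|\operatorname{Re}x|\ge L$. If $|t_1|\ge\frac12$ for $|\operatorname{Re}x|\le R$ and $|y|\le\frac12$, then*
$$\Lambda(x)\le C+CH_*e^{-c(R-|\operatorname{Re}x|)}\qquad\text{for }|\operatorname{Re}x|\le R-1 .$$

For a low eigenvalue, (5.2) and the smallness of $\gamma$ give $\Lambda\le C$ on $|\operatorname{Re}x|\le0.4L$. The next lemma therefore applies with $X_N=L/4$.

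**Lemma 5.4.** *Consider a sequence of eigenvalues and real centres $X_N$, with either $\sigma=0$ or $X_N\to\infty$. Suppose that, on windows around $X_N$ of diverging length, $\Lambda\le C$, $t_1\to1$ on $|y|\le\frac54$, and $t_0\to0$ on $|y|<\frac32$. Along a subsequence,*
$$t_m(X_N+\cdot)\to\chi_{m-1}(\vartheta)\quad\text{on }|y|<\tfrac32,\quad 1\le m\le b-1,\qquad\text{where }e^{i(b-1)\vartheta}=\lim\mu .$$

*Proof.* In the windows, $\hat t$ is bounded for $\frac52\le y\le2b-\frac52$, and $t_1$ is bounded for $|y|\le\frac52$. Equation (3.5) with $m=1$ reads
$$t_2=\hat t^+t_1^--t_1/t_0=\hat t^{[2b-1]}t_1^+-t_1/t_0 .$$
For $\frac32\le|y|\le\frac94$ we have $|1/t_0|\le1$, and $1/t_0\to0$ off the lines $|y|=\frac32$. Together with (4.2), this shows that $t_2$ is bounded on $|y|\le\frac94$.

Take subsequential limits. The limit of $t_2$ agrees with that of $\hat t^+$ for $\frac32<y<\frac94$, and with that of $\hat t^{[2b-1]}$ for $-\frac94<y<-\frac32$. It therefore continues to a bounded entire function of period $(2b-2)i$. By Liouville's theorem, $t_2$ and $\hat t$ tend to the same constant, which we write as $\chi_1(\vartheta)$. By (3.5), $t_3\to\chi_2(\vartheta)$ near the real axis and $t_1^{[\pm2]}\to1$.

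Thus $\langle v_p,\tilde v_r\rangle\to\chi_{m-1}(\vartheta)$, with $p-r=2m+3$, for $p,-r\in\{\frac12,\frac52,\frac92\}$. The recurrence (3.3) in $p$ and in $r$ propagates this to all $p,-r\in\frac12+2\mathbb N$ below $2b$. Indeed, it only involves $\hat t$ on $3\le y\le2b-3$, and the $\chi_m$ satisfy the limiting recurrence.

This covers each $t_m$ with $m\le b$ at one of the shifts $0$ and $1$. Vitali's theorem gives convergence in the whole strip for $m\le b-1$. Finally, (3.7) gives
$$\lim J=\chi_{b-1}-\chi_1\chi_{b-3}+2\chi_{b-4}=1+2\cos(b-1)\vartheta,$$
and we choose the sign of $\vartheta$ accordingly. ∎

### 5.3 A sum rule

It suffices to argue along a subsequence on which Lemma 5.4 holds at $X=L/4$. Since $b$ and $b-1$ are coprime, there is a bounded $\nu$ with
$$2\pi\nu/b\equiv\varphi_+,\qquad 2\pi\nu/(b-1)\equiv\vartheta+o(1)\pmod{2\pi}.$$
The constant solutions (3.8) then join the values of the $t_m$ at $+\infty$, for $s=1$, to their plateau values, for $s=0$. Along this path, take $\log t_0=0$ at $s=1$ and $\log t_1=0$ at $s=0$. We claim that
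$$I(\nu):=\int_{s=0}^{1}\log t_1\,d\log t_0=\frac{\pi^2}6-\frac{2\pi^2\nu^2}{b(b-1)}=-4\pi^2\,h(2\nu/b).\tag{5.3}$$

At $\nu=0$ the integral is $\int_0^1\log\frac{(s+1)(s+2)}2\,d\log(s(s+1))$, which equals $\pi^2/6$ by the inversion formula for the dilogarithm. For the dependence on $\nu$, put $A=(s+1)\alpha$ and apply the identity
$$d\log\frac{\sin a}{\sin(a+a')}\wedge d\log\frac{\sin a'}{\sin(a+a')}=da\wedge da'$$
to the pairs $(A-\alpha,2\alpha)$, $(A,\alpha)$ and $(A-\alpha,\alpha)$. The sum gives $d\log t_1\wedge d\log t_0=4\,dA\wedge d\alpha$. Stokes' theorem in $(s,\nu)$ then yields (5.3).

For nowhere vanishing functions $A,A'$ on a loop with base point $o$, define
$$\operatorname{hol}\{A,A'\}=\exp\frac1{2\pi i}\Big(\oint\log A\,d\log A'-\log A'(o)\oint d\log A\Big).$$
We use the following facts from [16].

- This is the holonomy of a line bundle on $(\mathbb C^*)^2$ with curvature $\frac1{2\pi i}d\log A\wedge d\log A'$.
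- It is bimultiplicative and antisymmetric, and it equals $\pm1$ on $\{A,A\}$ and on $\{A,1+A\}$.
- On the boundary of a domain where $A$ and $A'$ are meromorphic, it is the product of the tame symbols $\partial_x\{A,A'\}=\pm\big(A^{\operatorname{ord}_xA'}/A'^{\operatorname{ord}_xA}\big)(x)$.

We write symbols additively. With $Q=t_{b-2}$ and $S=t_{b-1}$, let $W=W_0+W'$, where
$$W_0=\{t_1^-,t_0\}+\{t_0^-,t_1\},$$
$$W'=\sum_{m=1}^{b-3}\big(\{t_{m+1}^-,t_m\}+\{t_m^-,t_{m+1}\}\big)-\sum_{m=1}^{b-2}\{t_m^-,t_m\}+\{Q^-Q,S\}+\{S/Q,z^{[-1/2]}\}.$$
Expanding bilinearly, modulo symbols $\{A,A\}$, we find $W_0^+-W_0=\{t_1,\mathcal Dt_0\}+\{t_0,\mathcal Dt_1\}$ and
$$W^+-W=\{t_1,\mathcal Dt_0\}+\sum_{m=1}^{b-2}\Big\{\frac{t_{m-1}t_{m+1}}{t_m},\mathcal Dt_m\Big\}+\Big\{\frac{Q^+Q}{z^{[1/2]}},\frac{S^+S}{z^{[1/2]}}\Big\}+\Big\{\frac QS,\frac{z^{[1/2]}z^{[-1/2]}}{S^3}\Big\}.\tag{5.4}$$

By (3.4) and (3.5), the terms of the sum and the next term have the form $\{A,1+A\}$. By (3.6), the last term is $-\sum_i\{\mu_i,1+\mu_iQ/S\}$, up to terms of that form. The next lemma plays the role of the quantisation conditions for the zeros. It is proved in Appendix A.2.

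**Lemma 5.5.** *At every point with $\operatorname{Re}x>0$, we have $\partial_xW\in\pm\mu^{\mathbb Z}$.*

Consider the following loop in the space of values of the functions in (5.4).

1. Let $x$ run from $X$ to $+\infty$, along the real axis slightly deformed to avoid zeros.
2. Follow (3.8) from $s=1$ down to $s=1/N$.
3. Close the loop by straight segments, interpolating $\log t_0$ linearly so that it is single-valued.

On the third piece, $t_0$ stays $O(1/N)$, and the other functions stay within $o(1)$ of their non-zero plateau values. The relations (3.4)–(3.6) hold exactly on the first two pieces and up to $o(1)$ on the third.

Let $\mathcal R$ be the half-strip between the first piece and its translate by $i$. The loops that define $\operatorname{hol}W'$ and $\operatorname{hol}W'^+$ differ by $\partial\mathcal R$ and a small triangle. We evaluate $W'^+-W'$ by (5.4), where only the factor $t_0$ of the term $m=1$ is missing. This gives
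$$\prod_{\mathcal R}\partial W'\in\pm\mu^{\mathbb Z}\exp\Big(\frac1{2\pi i}\oint\log t_0\;d\log\big(1+t_0t_2/t_1\big)+o(1)\Big).\tag{5.5}$$

The third piece contributes $o(1)$ to this integral. On the second piece $1+t_0t_2/t_1=t_1$, so it contributes $I(\nu)+o(1)$. On the first piece the integrand is $\ell_0\,d\log\mathcal Dt_1$, where $\ell_0=\log t_0$ satisfies $\ell_0^++\ell_0^-=\ell_0$. Shifting the contours in the terms with $t_1^\pm$, we get
$$\exp\Big(\frac1{2\pi i}\int_X^\infty\ell_0\,d\log\mathcal Dt_1\Big)=e^{-V/2\pi i}\prod_{\mathcal R}(\partial W_0)^{-1},$$
where
$$V=\int_X^{X+i}\ell_0^-\,d\log t_1+\int_X^{X-i}\ell_0^+\,d\log t_1 .$$

By (5.5) and Lemma 5.5, $I(\nu)-V\in2\pi^2\mathbb Z+4\pi^2\nu\mathbb Z+o(1)$. Replacing $\nu$ by $\nu+nb(b-1)$ changes $h(2\nu/b)$ by $n\nu$ plus an integer. Since $2\nu/b\in\varepsilon-gd/2+2\mathbb Z$, equation (5.3) shows that $-V/4\pi^2$ is within $o(1)$ of $\mathcal S(\varepsilon-gd/2)$.

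It remains to compute $V$. At $X=L/4$ we have $\ell_0=O(N^{3/4})$, while the error in Lemma 5.2 is $O(N^{-5/4})$. So we may replace $\log t_1$ by $-ae^\theta-\bar ae^{-\theta}$. The resulting expression is independent of $X$, since both functions solve $\ell^++\ell^-=\ell$. Letting $X\to\infty$, where $\ell_0\sim-2\sqrt3N_\sigma e^{-\theta}$, gives $V=-2\pi N_\sigma a+o(1)$. This proves Proposition 5.1. ∎

## 6 The scaling limit

### 6.1 Multiplicities

Eigenvalues depend continuously on $\sigma$ and $\varepsilon$. By discreteness, the labels $j,k$ of $\Delta$ and $\bar j,\bar k$ of $\bar\Delta$ are constant as long as the eigenvalue is low. By (5.1), it cannot cease to be low while $|\Delta|+|\bar\Delta|\le cN^\gamma$.

At $\sigma=1$, a low eigenvalue does not vanish at $\pm i/2$, and $N_\sigma=N-1$. Lemma 3.3(i) identifies it with an eigenvalue of the homogeneous row of length $N-1$, with the same weights. Hence *the multiplicity of given labels does not depend on $N$ or on $\operatorname{Re}\varepsilon$, as long as $|\Delta|+|\bar\Delta|\le cN^\gamma$.* From now on the row is homogeneous.

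We deduce the uniform bound
$$\mathcal N_N(E)\le\exp(CE^{3/4}),\qquad E\ge1.\tag{6.1}$$
Let $c_1$ be a small constant. If $E\ge c_1N^\gamma$, this is Proposition 4.2 with $\delta=\gamma/4$. Otherwise, the eigenvalues counted have $|\Delta|+|\bar\Delta|\le CE$. We can then shorten the row to a length $N'\le CE^{1/\gamma}$ without changing their weights. Thus $\mathcal N_N(E)\le\mathcal N_{N'}(CE)$, and Proposition 4.2 applies again.

When $M/N$ tends to a positive limit, (4.2) and (6.1) show that the sum of $|t_1(x_0)|^M$ over all sectors and eigenvalues is bounded, with uniformly small tails.

Two further facts restrict the labels. First, at $x=3i/2$ the normalised transfer matrix is the twisted translation by one site, so $t_1(3i/2)^N=\omega^d$. By (5.1), $\Delta-\bar\Delta\in-\varepsilon d/2+\mathbb Z+o(1)$. The imaginary part gives $j=\bar j$, and the real part gives $k-\bar k\in\mathbb Z$. We may therefore write the stable multiplicity as $n_d(k,\bar k)$; the label $j$ is absorbed by varying $\operatorname{Re}\varepsilon$.

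Second, take $Y=1/20$, so that $\chi_2^*<7$. Near $x=\pm L$ we have $t_0\approx\exp(-2\sqrt3Ne^{-|\theta|})$. Inserting this in (4.2) at $x=L/4$, and comparing with Lemma 5.2, gives
$$\operatorname{Re}\Delta\ge-\chi_2^*/4\pi^2-o(1)>-\tfrac15 .$$
Choosing $\operatorname{Re}\varepsilon$ so that $\varepsilon+2j-gd/2=iY$ shows that $k>-\frac12$. Hence $k\ge0$, and likewise $\bar k\ge0$.

Let $x_0$ be the point that corresponds to $u$. By (5.1), $t_1(x_0)^M\to q^\Delta\bar q^{\bar\Delta}$. So, uniformly on $\operatorname{Im}\varepsilon=1/20$,
$$\kappa^{-MN}\operatorname{tr}_{\mathsf V_{N,d}}\mathbf T^M\to(q\bar q)^{1/24}F_d(\tau)\sum_jq^{h(\varepsilon+2j-gd/2)}\bar q^{\,h(\varepsilon+2j+gd/2)},\tag{6.2}$$
where
$$F_d(\tau)=\sum_{k,\bar k}n_d(k,\bar k)\,q^{k-1/24}\bar q^{\,\bar k-1/24}.$$
By (6.1), this series converges on the whole upper half-plane. Taking Fourier coefficients in (2.1) and computing a Gaussian integral, we obtain
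$$\kappa^{-MN}Z_{M,N}(d',d)\to\sqrt{\frac g{4\tau_2}}\,F_d(\tau)\exp\Big(-\frac{\pi g}{4\tau_2}|d'+d\tau|^2\Big).\tag{6.3}$$

### 6.2 Modular invariance

Rotating the lattice exchanges $M$ and $N$, changes $u$ into $3\lambda-u$ and preserves $\kappa$. It thus changes $\tau$ into $-1/\tau$, and it sends the fluxes $(0,d)$ to $(\pm d,0)$. From (6.3),
$$F_d(\tau)=|\tau|\,F_0(-1/\tau)\qquad\text{for }\tfrac\pi3\le\arg\tau\le\tfrac{2\pi}3 .$$
In particular $F_d=F_0$ for all $d$. Define a holomorphic function of two variables in the upper half-plane by
$$G(\tau,\tau')=\eta(\tau)\eta(\tau')\sum_{k,\bar k}n_0(k,\bar k)\,e^{2\pi i[(k-1/24)\tau+(\bar k-1/24)\tau']}.$$

The identity $G(-1/\tau,-1/\tau')=G(\tau,\tau')$ holds on an open part of the totally real set $\tau'=-\bar\tau$, and hence everywhere. Since $k,\bar k\in\frac12\mathbb Z$ and $k+\bar k\in\mathbb Z$, the function $G$ is also invariant under $(\tau,\tau')\mapsto(\tau+1,\tau'+1)$ and under $\tau\mapsto\tau+2$.

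Thus $G$ is invariant under the diagonal action of $SL_2(\mathbb Z)$. By conjugation, it is invariant under $\Gamma(2)$ acting on $\tau$ alone. For fixed $\tau'$, it is bounded at the cusp $\infty$ because $k\ge0$. The diagonal invariance makes it bounded at the other cusps too. A bounded holomorphic modular function is constant, so $G$ does not depend on $\tau$. By symmetry it does not depend on $\tau'$ either. Therefore
$$F_d(\tau)=\frac{n_0(0,0)}{|\eta(\tau)|^2},\qquad n_d(k,\bar k)=n_0(0,0)\,p(k)\,p(\bar k),$$
and the half-integer labels do not occur.

**Lemma 6.1.** *We have $n_0(0,0)=1$.*

The general proof is in Appendix A.3. For $b=4$ there is a shorter one. In that case $\rho_1=\frac12(\cosh2\lambda x+\cos\lambda)$ solves the same equation as $\kappa$, is zero-free in $|y|\le1$ and has the same asymptotics. So $\kappa=\rho_1$. Giving weight zero to all loops leaves only the empty configuration, and so
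$$\sum_{d',d}\cos\big(\tfrac\pi2\gcd(d',d)\big)\,\kappa^{-MN}Z_{M,N}(d',d)=1 .$$
We pass to the limit using (6.3) and the domination proved below. As $\tau_2\to\infty$ only $d=0$ survives, and it contributes $n_0(0,0)$ because $h(\frac12)=0$.

### 6.3 Proofs of the main results

*Proof of Theorem 2.1.* The bound (6.1) holds for every fixed $Y>0$. By (2.1) and the reversal of orientations, the spectrum for $(\varepsilon,d)$ equals that for $(-\varepsilon,-d)$. Hence the sum of $|t_1(x_0)|^M$ is bounded on both lines $\operatorname{Im}\varepsilon=\pm Y$.

The determinants and traces are entire and periodic in $\varepsilon$. By the maximum principle, they are locally bounded uniformly in $M$ and $N$. They converge to the stated limits on $\operatorname{Im}\varepsilon=1/20$, so Vitali's theorem proves (i) and (ii).

The limit in (iii) is (6.3). The bounds on the two lines give $\kappa^{-MN}|Z_{M,N}(d',d)|\le C_Ye^{-\pi Y|d'|}$. Rotating the lattice gives the same bound with $d$ in place of $d'$. As $Y$ is arbitrary, the last claim follows. ∎

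*Proof of Corollary 2.2.* Take $b=4$ and $u=\lambda$, so that $\beta=0$, $g=\frac32$ and $\kappa=\rho_1$. Cutting each face into two triangles turns the model into the honeycomb model. After division by $\rho_1$, each visited vertex has weight $1/(2\cos\lambda)=(2+\sqrt2)^{-1/2}$.

Let $W_n$ be the total weight of the sets of $n$ disjoint polygons of class $\pm w$. For $\ell\ne0$, the coefficient of $e^{i\ell\chi}$ in $\sum_nW_n(2\cos\chi)^n$ is $\kappa^{-MN}Z_{M,N}(\ell d',\ell d)$. Extracting the term linear in $2\cos\chi$ gives
$$W_1=\sum_{n\ge0}(-1)^n(2n+1)\,\kappa^{-MN}Z_{M,N}\big((2n+1)d',(2n+1)d\big).$$
We apply Theorem 2.1(iii) and Jacobi's identity $\eta(it)^3=\sum_{n\ge0}(-1)^n(2n+1)e^{-\pi t(2n+1)^2/4}$. ∎

## 7 Conclusion

For $\lambda=\pi/2b$ with $b\ge3$, the $T$-system and its closure determine the complete conformal spectrum of the periodic dilute $A_2^{(2)}$ model. The analyticity that is usually assumed follows from the maximum principle, and no classification of the patterns of zeros is needed. For self-avoiding polygons, this gives exact scaling limits, with their constants and their full dependence on the shape of the torus.

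Several questions remain open. For other values of $\lambda$, the hierarchy closes only after the shifts have left the region where the normalisation is regular, and our maximum principle does not apply. The case $b=2$ would need a separate sum rule. On the strip of [1], there is no twist to move away from degeneracies, and a rotation does not map a trace to a trace. The characters expected there are therefore still unproved. Finally, our results concern spectra and partition functions. They do not establish the convergence of the curves themselves.

## Appendix A. Technical proofs

### A.1 Proof of Lemma 5.3

On $|y|\le\frac32$, the normalisation of the two special columns is comparable to the homogeneous one. So (4.2) gives $\Lambda\le C$ there. We multiply (3.5), with $m=1$, by the normalisations and solve for $T^\pm$. This gives
$$\Lambda(x)\le C+\log^-|t_1(x\mp2i)|\qquad\text{for }\tfrac32\le\pm y\le\tfrac52 .\tag{A.1}$$
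In the remaining strip $\frac52\le y\le2b-\frac52$, the function $\Lambda$ is subharmonic and bounded above. It is therefore at most the Poisson integral of the boundary values (A.1). The Poisson kernel decays exponentially. So the second claim of the lemma follows once we show that $H_\infty:=\sup_XH(X)$ is at most $CH_*$. Note that $H_\infty$ is finite, since $t_1$ has non-zero limits at infinity.

The half-cylinder $\operatorname{Re}x>L-1$ is a disc in the variable $e^{-2\lambda x}$. By (3.2), the Laplacian of $N\mathsf w$ is carried by two rays, with density $O(Ne^{-\pi\operatorname{Re}x/3})$. Its Green potential in this disc is bounded. Hence $\Lambda$ is within $O(1)$ of a subharmonic function $\tilde\Lambda$ on the disc. The value of $\tilde\Lambda$ at the centre is $\log|\chi_1(\varphi_+)|+O(1)=O(1)$.

Let $P$ be the maximum of $\tilde\Lambda^+$ on the circle $\operatorname{Re}x=L$. The sub-mean inequality on small discs, combined with the bounds above, gives
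$$P\le C+C\int e^{-c|X-L|}H(X)\,dX\le CH_*+Ce^{-cR_0}H_\infty .$$

On $\operatorname{Re}x\ge L$, the function $P-\tilde\Lambda$ is non-negative and superharmonic, and it is at most $P+C$ at the centre. By the Riesz representation, its means on the radial segments $[X,X+1]+iy$ with $X\ge L+1$ are at most $C(P+1)$. Thus $H(X)\le C(P+1)$ for $X\ge L+1$.

The same argument applies at the left end. Altogether $H_\infty\le CH_*+Ce^{-cR_0}H_\infty$, with $C$ independent of $R_0$. For large $R_0$ we obtain $H_\infty\le CH_*$ and $P\le CH_*$, which proves both claims. ∎

### A.2 Proof of Lemma 5.5

Fix $x_*$ with $\operatorname{Re}x_*>0$. All translates $t_0^{[c]}$ are holomorphic and non-zero near $x_*$.

We add small constants to the $2b$ germs $\hat t^{[0]},\dots,\hat t^{[2b-1]}$ at $x_*$, and we extend them by the rule $\hat t^{[2b]}=\hat t\,t_0^-/t_0^+$. Lemma 3.1 still holds. The $\mu_i$ are now holomorphic germs, close to the distinct numbers $1,\mu,\mu^{-1}$. By (5.4), for each integer $c$,
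$$\partial_xW^{[c+1]}/\partial_xW^{[c]}=\pm\prod_i\mu_i(x)^{n_i},\tag{A.2}$$
with exponents that stay bounded as the perturbation tends to zero.

For fixed $x$, the functions in $W^{[c]}$ are non-zero polynomials in the $2b$ values $\hat t^{[j]}(x)$. They involve only the indices $c-b+1\le j\le c+b-2$, and so they do not depend on the value with index $c+b$ modulo $2b$. A non-constant polynomial involves at least one variable. It therefore cannot divide one of these functions for every $c$.

It follows that the set of values for which every $W^{[c]}$ contains a vanishing function has codimension at least two. Since $x$ ranges over one complex dimension, almost every perturbation avoids this set for all $x$ near $x_*$.

For such a perturbation and each $x$, some $W^{[c]}$ with $0\le c<2b$ involves only non-vanishing functions, and its tame symbol is $1$. By (A.2), $\partial_xW$ is a product of bounded powers of the $\mu_i(x)$, up to sign. The product of these tame symbols over a small disc is the holonomy of $W$ along its boundary. As the perturbation is removed, this holonomy tends to $\partial_{x_*}W$, which therefore lies in $\pm\mu^{\mathbb Z}$. ∎

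### A.3 Proof of Lemma 6.1

We take $\varepsilon=iY$ with $Y=1/20$, $d=0$ and $N$ even.

**The positive solution.** Allow two columns with inhomogeneities $\pm i\sigma$, for $0\le\sigma\le\frac32$. Then $0\le t_0\le1$ on the real line. Iterating $\Phi$ from $A^*$ gives a fixed point $\bar A=(\bar t_1,\dots,\bar t_{b-1},\bar z)$. It lies above the constant solution (3.8) with $s=0$, so $\bar t_1\ge1$. The comparison argument of Proposition 4.1 shows that the moduli of any eigenvalue are bounded by $\bar A$.

In logarithmic coordinates and on bounded real sets, the derivative $\Phi'$ is a positive operator with $\Phi'\mathbf v\le(1-c)\mathbf v$. So $\Phi$ is a contraction, for the supremum norm weighted by $\mathbf v$, in a complex neighbourhood of $\bar A$ of uniform size. In particular $\bar A$ depends continuously on $\sigma$.

Suppose that an eigenvalue coincides with $\bar A$ on the real line. Then equality holds in (4.1), and its components are bounded away from zero in the strips used in the definition of $\Phi$. An eigenvalue that is uniformly close to it in these strips is zero-free there. It is then a fixed point of $\Phi$, and so it equals the positive solution.

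The multiplicity of $\bar A$ as an eigenvalue is therefore independent of $\sigma$. By Lemma 3.3(ii), it is the same for $N$ and $N-2$. For $N=0$ it equals one, since $T=1+\omega+\omega^{-1}$. So $\bar A$ is a simple eigenvalue of the homogeneous row. The function $\bar t_1$ is real, even and at least $1$. By (5.1), its weights are equal, real and at most $o(1)$. Hence $j=k=\bar k=0$, and $n_0(0,0)\ge1$.

**Uniqueness.** Suppose that, along a sequence $N\to\infty$, another eigenvalue has the same weights. We show that $t_m-\bar t_m\to0$ uniformly on $|y|\le1$. This contradicts the contraction property.

*Near $\pm L$.* Let $R\le L$ be maximal such that $t_1$ and $\bar t_1$ both satisfy the hypothesis of Lemma 5.2. Their coefficients $a$ agree up to $o(1/N)$, and so do their coefficients $\bar a$. Translate by $R$ and take subsequential limits; the case of $-R$ is symmetric. In the limit, $\log(t_1/\bar t_1)=O(e^{5\theta})$ as $x\to-\infty$. On the other hand, (4.1) gives
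$$\log\frac{\bar t_1}{|t_1|}\ \ge\ P_1*\log\frac{\bar t_1+t_0\bar t_2}{|t_1+t_0t_2|}.$$
The integrand is non-negative, and $P_1$ decays only like $e^{-\pi|x|/2}$. So the integrand vanishes identically.

Thus $|t_1|=\bar t_1$, the function $t_1$ has no zeros in $|y|<1$, and equality in the triangle inequality gives $\mathcal Dt_1=\mathcal D\bar t_1$. The function $\ell=\log(t_1/\bar t_1)$ solves $\ell^++\ell^-=\ell$. Its real part is bounded above on $|y|\le1$ and vanishes on the real line, so it is bounded by reflection. Hence $\ell=0$, and the two limits agree.

If $L-R\to\infty$, then $\bar t_1\to1$ near $\pm R$ by (4.2), and so $t_1\to1$ there too. This contradicts the maximality of $R$. So $L-R$ is bounded, and the limit of $t_0$ near $\pm L$ is not zero. Equation (3.5) then gives $t_m-\bar t_m\to0$ near $\pm L$, for all $m\le b-1$. In particular, $H_*$ is bounded for both eigenvalues.

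*Beyond $\pm L$.* We use Lemma 5.3 and the discs of Appendix A.1. After division by a common holomorphic factor, the two polynomials $T$ form bounded families of holomorphic functions on these discs. Their limits agree on an open set, and hence everywhere. As $t_0^{\pm1}$ is bounded there, $t_m-\bar t_m\to0$ uniformly for $|\operatorname{Re}x|\ge L+1$ and $|y|\le1$.

*Between $-L$ and $L$.* By Lemmas 5.2 and 5.3, Lemma 5.4 applies around any centres with $L-|X_N|\to\infty$. There the functions $t_m$ and $\bar t_m$ are close to constants, which belong to a finite set. By continuity in $X$, these constants do not change across the interval. They are the same for the two eigenvalues, because the eigenvalues agree near $\pm L$.

This proves the uniform convergence, and so $n_0(0,0)=1$. ∎
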